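\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm,esint}
\usepackage[margin=0.8in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\def\eps{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\RCD}{RCD}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
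\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\title[Compactness and spectral gaps under $L^1$ Ricci bounds]{Compactness and Sharp Spectral Gap Estimates under $L^1$ Ricci Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C21, 53C23, 58C40}

\begin{document}
\begin{abstract}
Comparison geometry with integral Ricci curvature bounds requires the curvature defect to be small in $L^p$ for some $p>n/2$. We show that smallness in $L^1$ is enough in every dimension, provided that one cuts out a set of small volume, boundary area and capacity. What remains is close to an RCD space at most points. Its bounded pieces satisfy the spectral gap estimate of Kr\"oger and Bakry--Qian up to an arbitrarily small error. No bound on the diameter, the volume or the Sobolev constant is assumed, and the exponent $1$ cannot be lowered.
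\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$, and $\lambda_1(M)$ is the smallest positive eigenvalue of $-\Delta$. The classical bounds $\lambda_1\ge nK$ of Lichnerowicz \cite{Lic} and $\lambda_1\ge\pi^2/D^2$ of Zhong and Yang \cite{ZY} are two cases of a single comparison theorem.

\begin{thmx}[Kr\"oger \cite{Kro}, Bakry--Qian \cite{BQ}]\label{thm:BQ}
If $\Ric\ge(n-1)K$ and $\diam(M)\le D$, then $\lambda_1(M)\ge\lambda_1(n,K,D)$.
\end{thmx}

Here $\lambda_1(n,K,D)$ is the first positive Neumann eigenvalue of $(c^{n-1}w')'+\lambda c^{n-1}w=0$ on $[-\frac D2,\frac D2]$, where $c''+Kc=0$, $c(0)=1$ and $c'(0)=0$. For $K>0$ and $D\ge\pi/\sqrt K$ we set $\lambda_1(n,K,D)=nK$.

Let $\rho_K$ be the smallest nonnegative function with $\Ric\ge(n-1)K-\rho_K$, and put
\[
\kappa(p,K)=\Big(\fint_M\rho_K^p\,d\mathrm V\Big)^{1/p}.
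\]
Since the work of Gallot \cite{Gal} and Petersen and Wei \cite{PW}, much of comparison geometry has been extended to manifolds on which $\kappa(p,K)$ is small for some $p>n/2$. Aubry \cite{Aub} did this for the Lichnerowicz estimate, and Ramos Oliv\'e, Seto, Wei and Zhang \cite{RSWZ} for the Zhong--Yang estimate. The general case is recent.

\begin{thmx}[Ramos Oliv\'e--Seto--Tuerkoen \cite{RST}]\label{thm:RST}
Let $p>n/2$ and $\alpha\in(0,1)$. If $\diam(M)\le D$ and $\kappa(p,K)$ is small in terms of $n,p,K,D,\alpha$, then $\lambda_1(M)\ge\alpha\lambda_1(n,K,D)$.
\end{thmx}

In the same range of exponents, Ketterer \cite{Ket} showed that limits with $\kappa(p,K)\to0$ satisfy a synthetic Ricci curvature bound. Carron, Mondello and Tewodrose \cite{CMT} obtained results of this kind under a Kato condition, which is a uniform bound on a potential of $\rho_K$.

\begin{remark}\label{rem:necks}
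The reason for the threshold $n/2$ is that a neck of radius $r$ contributes only $O(r^{n-2p})$ to $\int\rho_K^p$. For $p<n/2$ one can therefore take connected sums and attach handles at no cost. Connected sums destroy the spectral gap, and handles make the diameter as small as one likes. Theorem \ref{thm:RST}, volume doubling and Gromov--Hausdorff precompactness all fail.
\end{remark}

In these examples the damage is undone by cutting the necks. We prove that a small cut always suffices, down to the exponent $p=1$ and with no further assumption on $M$.

Let $\Omega\subset M$ be a compact domain with smooth boundary, not necessarily connected. We write $d_\Omega$ for its intrinsic distance and $B_\Omega$ for the corresponding balls. For $x\in\Omega$, let $\Omega_x$ be the component of $\Omega$ containing $x$, with base point $x$, distance $d_\Omega$ and measure $\vol/\vol(B_\Omega(x,1))$. Let $\cR$ be the compact class of pointed $\RCD((n-1)K,n)$ spaces whose unit ball has measure one, including the one-point space. Fix a metric $\mathbf d$ for pointed measured Gromov convergence (see Section \ref{sec:rcd}). Finally, $\capa(S)$ is the infimum of $\int(\chi^2+|\nabla\chi|^2)\,d\mathrm V$ over smooth functions with $\chi\ge1$ on $S$.

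\begin{theorem}\label{thm:main}
For $n\ge2$, $K\in\mathbb R$ and $\delta\in(0,1)$ there is $\eps=\eps(n,K,\delta)>0$ with the following property. If $\kappa(1,K)<\eps$, then there are a compact smooth domain $\Omega\subset M$ and a Borel set $G\subset\Omega$ such that
\[
\vol(M\setminus G)+\area(\partial\Omega)+\capa(M\setminus\Omega)\le\delta\vol(M),
\]
and $\mathbf d(\Omega_x,\cR)\le\delta$ for every $x\in G$.
\end{theorem}

The statement is false with $\kappa(p,K)$ in place of $\kappa(1,K)$ for any $p<1$; see Appendix \ref{app}. Since the diameter is arbitrary, the ball $B_\Omega(x,1)$ may carry a fraction of the volume that is far smaller than $\eps$. The proof also shows that the heat flow of the uncut manifold converges to that of the limit space (Proposition \ref{prop:limit}).

For the spectral gap we need two more terms. A \emph{cluster} of $G$ is an equivalence class for the relation of being joined by a finite chain in $G$ with steps of $d_\Omega$-length at most $1$. For a set $E\subset M$ of positive measure, let
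\[
\lambda_1(E)=\inf\Big\{\int_E|\nabla u|^2\ :\ u\in\Lip(M),\ \int_Eu=0,\ \int_Eu^2=1\Big\}.
\]
For a smooth domain this is the Neumann spectral gap.

\begin{theorem}\label{thm:gap}
Let also $\alpha\in(0,1)$ and $D>0$. If $\kappa(1,K)<\eps(n,K,\delta,\alpha,D)$, then $\Omega$ and $G$ in Theorem \ref{thm:main} can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] For every cluster $\Gamma$ of $G$ of $d_\Omega$-diameter at most $D$, there is a set $E$ of finite perimeter in the $\delta/2$-neighborhood of $\Gamma$ in $\Omega$ such that
\[
\vol(E\triangle\Gamma)+\Per(E)\le\delta\vol(\Gamma),\qquad \lambda_1(E)\ge\alpha\lambda_1(n,K,D).
\]
\item[(ii)] If $K>0$, every cluster has $d_\Omega$-diameter at most $\pi/\sqrt K+\delta$.
\end{enumerate}
\end{theorem}

Combining (i) and (ii) gives the theorems of Myers and Lichnerowicz in $L^1$.

\begin{corollary}
Let $K>0$ and $\alpha,\delta\in(0,1)$. If $\kappa(1,K)<\eps(n,K,\alpha,\delta)$, then there are disjoint sets $E_1,\dots,E_N\subset M$ with
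\[
\vol\Big(M\setminus\bigcup_jE_j\Big)+\sum_j\Per(E_j)\le\delta\vol(M),\qquad \diam(E_j)\le\frac{\pi}{\sqrt K}+\delta,\qquad\lambda_1(E_j)\ge\alpha nK.
\]
\end{corollary}

To our knowledge, no result of this kind was known for any $p<n/2$. The closest work with small exponents is in K\"ahler geometry, where Sz\'ekelyhidi \cite{Sze}, Fu, Guo and Song \cite{FGS}, and Guo, Song and Sturm \cite{GSS} use integral Ricci bounds along a smoothing to show that singular K\"ahler metrics are RCD. In that setting a uniform Sobolev inequality is available, and the limit is known in advance to be smooth off a set of capacity zero. For scalar curvature, Dong and Song \cite{DS} obtained convergence after removing a set of small boundary area, and Lee, Naber and Neumayer \cite{LNN} obtained it after changing the notion of distance.

The first difficulty in the proof is the term $\int\rho_K|\nabla v|^2$ in the Bochner formula. An $L^1$ bound controls it only if $\nabla v$ is bounded, and on a thin neck it is not. We replace the Laplacian by a quasilinear operator with essentially bounded flux. This produces a bounded vector field that is close to $\nabla v$ together with its curl and divergence. The construction is in the spirit of Lipschitz truncation \cite{AF}, and the device of testing on superlevel sets of the gradient is familiar from Cianchi and Maz'ya \cite{CM}. Random sums extend it to many functions at once.

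The second difficulty is the absence of volume doubling. We start from a partition of unity at a very small scale and evolve it by resolvents, doubling the time scale at each step. The dissipation of Fisher information, as in \cite{Vil}, controls the energy, and the mass lost at the successive steps is summable. We then choose a conformal factor, close to $1$ in $L^2$, that makes distances as large as possible. For this metric the limits at typical points are RCD spaces. In the last step the conformal factor is traded for a cut. The constant $\eps$ comes from a compactness argument and is not explicit.

\subsection{Overview of the Paper}
Section \ref{sec:prelim} contains notation and the results we quote. The truncation of gradients is in Section \ref{sec:trunc}, and the volume comparison in Section \ref{sec:vol}. Section \ref{sec:limit} identifies the limit spaces. Theorems \ref{thm:main} and \ref{thm:gap} are proved in Sections \ref{sec:main} and \ref{sec:gap}.

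\section{Notation and Preliminaries}\label{sec:prelim}

We write $k=(n-1)K$, $\rho=\rho_K$ and $\kappa=\kappa(1,K)$. Integrals and norms refer to $m=\vol/\vol(M)$ unless another measure is named, and $\|\cdot\|$ is the $L^2$ norm. Constants $C$ depend only on $n$ and an upper bound for $|K|$. We put
\[
P_t=e^{t\Delta},\qquad R_\tau=(1-\tau\Delta)^{-1},\qquad R=R_1.
\]
In an inequality between functions, $o(1)$ denotes a sequence of functions whose $L^2$ norms tend to zero. A parameter that tends to its limit \emph{slowly} is chosen by a diagonal argument.

\subsection{The Bochner formula for vector fields}
We identify vector fields with one-forms. For $Y\in W^{1,2}$ one has, weakly,
\begin{equation}\label{eq:div}
\diver\big(\nabla_YY-(\diver Y)Y\big)=\tr(\nabla Y\circ\nabla Y)+\Ric(Y,Y)-(\diver Y)^2.
\end{equation}
Moreover $\tr(\nabla Y\circ\nabla Y)=|\nabla Y|^2-|dY|^2$ and $\nabla_YY=\frac12\nabla|Y|^2+dY(Y,\cdot)$. Hence, for $0\le\varphi\in C^1$ with bounded Laplacian,
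\begin{equation}\label{eq:boch}
\begin{split}
\int\varphi\big(|\nabla Y|^2+k|Y|^2\big)\le{}&\int\Big(\varphi(\diver Y)^2+\diver Y\,\langle Y,\nabla\varphi\rangle+\tfrac12|Y|^2\Delta\varphi\Big)\\
&+\int\Big(\varphi|dY|^2+\varphi\rho|Y|^2+|dY||Y||\nabla\varphi|\Big).
\end{split}
\end{equation}
We use this together with $|\nabla Y|^2\ge(\diver Y)^2/n$.

\begin{definition}
Let $\|Y\|_H^2=\|Y\|^2+\|dY\|^2+\|\diver Y\|^2$. For $f\in L^2$ and $0<L\le\infty$, put
\[
Q_L(f)=\inf\Big\{\|Y-\nabla Rf\|_H^2+\int\rho|Y|^2\ :\ Y\in W^{1,2},\ |Y|\le L\Big\},\qquad Q=Q_\infty.
\]
\end{definition}

Since $\|\nabla Rf\|_H\le\|f\|$, we have $Q_L(f)\le\|f\|^2$, and $\sqrt{Q_L}$ is $1$-Lipschitz on $L^2$. The function $\sqrt Q$ is a seminorm.

\subsection{Conformal distances}
A \emph{weight} is a continuous function $b\ge0$ on $M$. We write $d_b$ and $B_b$ for the distance and the open balls of the metric $(1+b)^2g$. Measures, gradients and Laplacians always refer to the original metric $g$. Taking a maximal $2r$-separated subset, we see that every $S\subset M$ contains finitely many points $x_a$ such that
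\begin{equation}\label{eq:cover}
\text{the balls }B_b(x_a,r)\text{ are disjoint, and }S\subset\bigcup_aB_b(x_a,2r).
\end{equation}

\subsection{RCD spaces and convergence}\label{sec:rcd}
Let $(X,d)$ be a complete separable metric space with a Borel measure $\mu$ of full support. It is an $\RCD(k,n)$ space if the following four conditions hold:
\begin{itemize}
\item $\mu(B(x,r))\le e^{A(1+r^2)}$ for some $x$, some $A$ and all $r$;
\item the Cheeger energy $\int|\nabla f|^2d\mu$ is a quadratic form;
\item every $f\in W^{1,2}$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative;
\item for all $v,\varphi\in D(\Delta)$ with $\Delta v\in W^{1,2}$, $\varphi\ge0$ and $\varphi,\Delta\varphi\in L^\infty$,
\begin{equation}\label{eq:BE}
\int\Big(\tfrac12|\nabla v|^2\Delta\varphi-\varphi\langle\nabla v,\nabla\Delta v\rangle\Big)d\mu\ge\int\varphi\Big(\tfrac1n(\Delta v)^2+k|\nabla v|^2\Big)d\mu.
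\end{equation}
\end{itemize}
See \cite{AGS,EKS,AMS} for the equivalence with the definition by optimal transport. Such spaces are proper and geodesic, and their spheres of positive radius are null sets. Their diameter is at most $\pi/\sqrt K$ if $K>0$. If they are compact, they have compact resolvent and satisfy Theorem \ref{thm:BQ} \cite{JZ,CaM}.

We take the following facts from \cite{GMS}. Pointed spaces $(X_i,d_i,\mu_i,x_i)$ converge to $(X,d,\mu,x)$ in the pointed measured Gromov (pmG) sense if they embed isometrically in one complete separable space $Z$ so that $x_i\to x\in X=\operatorname{supp}\mu$, and $\mu_i\to\mu$ against bounded continuous functions with bounded support. Equivalently, for each $N$, the distributions under $\mu_i^{\otimes N}$ of the matrices of distances between $x_i,y_1,\dots,y_N$ converge vaguely. A sequence is precompact if it has the following property.
\begin{enumerate}
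\item[(P1)] There is $A$ such that $0<\liminf\mu_i(B(x_i,r))\le\limsup\mu_i(B(x_i,r))\le e^{A(1+r^2)}$ for all $r>0$. For all $r,\eta>0$, a bounded number of balls of radius $\eta$ cover $B(x_i,r)$ up to a set of $\mu_i$-measure $\eta$.
\end{enumerate}

Let $\Lip_{bs}(Z)$ denote the Lipschitz functions with bounded support. Functions $f_i\in L^2(\mu_i)$ converge \emph{strongly} to $f$ if for each $\eta>0$ there is $h\in\Lip_{bs}(Z)$ with $\|f-h\|_{L^2(\mu)}+\limsup\|f_i-h\|_{L^2(\mu_i)}<\eta$. Weak convergence is defined by testing against strongly convergent sequences, and bounded sequences are weakly precompact. The Cheeger energy of $X$ is the $L^2$ relaxation of $\int(\lip_af)^2d\mu$, $f\in\Lip_{bs}(Z)$, where $\lip_af$ is the asymptotic Lipschitz constant in $Z$ \cite{AGS2,DGP}. The function $\lip_af$ is upper semicontinuous.

\section{Gradient Truncation}\label{sec:trunc}

In this section we show that $Q_L$ is small when $\kappa$ is small, and we draw two consequences.

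\subsection{A resolvent with bounded flux}

\begin{lemma}\label{lem:res}
Let $f$ be Lipschitz and $\tau,\ell,\gamma>0$. There are a smooth increasing function $\phi$, with $\phi(s)\le s$ and equality on $[0,\ell]$, and a function $u\in C^2(M)$ such that, with $s=|\nabla u|$ and $V=\phi(s)\nabla u/s$,
\[
u-\tau\diver V=f,\qquad\|u\|_\infty\le\|f\|_\infty,\qquad\|u-f\|^2\le\tau\|\nabla f\|^2,\qquad\int\rho|V|^2\le8\ell^2\kappa+\gamma.
\]
If $\omega=\omega(s)$ is smooth and nondecreasing, vanishes near $s=0$, and equals $1$ for $s\ge\ell$, then
\begin{equation}\label{eq:level}
\int s\omega'|\nabla s|^2\le\int\diver(\omega V)\diver V+|k|\int\omega s\phi+\int\rho|V|^2.
\end{equation}
\end{lemma}

\begin{proof}
For small $\beta>0$ choose a concave $\phi$ with $\phi(s)=s$ on $[0,\ell]$, $\phi'\ge\beta$ and $\phi\le2\ell+\beta s$. Let $\Phi$ be its primitive with $\Phi(0)=0$, and let $u$ minimize $\int(2\tau\Phi(|\nabla u|)+(u-f)^2)$. The Euler--Lagrange equation is uniformly elliptic, so $u\in C^2$. The maximum principle gives $\|u\|_\infty\le\|f\|_\infty$. Comparison with $f$ gives $\tau\beta\|s\|^2+\|u-f\|^2\le\tau\|\nabla f\|^2$. Thus $\int\rho|V|^2\le8\ell^2\kappa+2\beta\|\rho\|_\infty\|\nabla f\|^2$, and the last term is at most $\gamma$ for small $\beta$.

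We have $\nabla V=S\circ\nabla^2u$, where $S$ is symmetric with the positive eigenvalues $\phi'$ and $\phi/s$. Hence $\tr(\nabla V\circ\nabla V)=|S^{1/2}\nabla^2u\,S^{1/2}|^2\ge0$. Where $\omega'\ne0$ we have $V=\nabla u$ and $\nabla_VV=s\nabla s$. Testing \eqref{eq:div} for $V$ against $\omega$ gives \eqref{eq:level}.
\end{proof}

\begin{theorem}\label{thm:trunc}
Let $L\ge1$ and $\kappa\le L^{-14}$. Let $f_j$ be countably many functions with $|f_j|\le1$, and let $h_j>0$ be numbers with $\sum_jh_jf_j^2\le1$ on $M$. Then
\[
\sum_jh_jQ_L(f_j)\le CL^{-12}.
\]
\end{theorem}

\begin{proof}
Since $Q_L(f)\le\|f\|^2$, we may assume that $L=2^{13}\ell^2$ with $\ell\ge1$. Put $\epsilon=\ell^2\kappa+\ell^{-26}$.

\textbf{Step 1.} \emph{If $|f|\le1$, then $Q_{2^{13}\ell}(f)\le C\epsilon$.}
We may assume that $f$ is smooth. Apply Lemma \ref{lem:res} with $\tau=1$, with $2^{13}\ell$ in place of $\ell$, and with $\gamma=\ell^{-26}$. Then $|u|\le1$, $|\diver V|\le2$ and $\int s\phi=\int u(f-u)\le1$.

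For $0\le a\le12$ choose $\omega_a$ rising from $0$ to $1$ on $[2^a\ell,2^{a+1}\ell]$, with $s\omega_a'\le4$. Put
\[
m_a=m\{s>2^a\ell\},\qquad I_a=\int s\omega_a'|\nabla s|^2,\qquad N_a=\int\omega_as\phi.
\]
By the Cauchy--Schwarz inequality, $\int|\diver(\omega_aV)|\le2m_a+2\sqrt{m_aI_a}$. The same bound holds for $N_a=-\int u\diver(\omega_aV)$. Therefore \eqref{eq:level} gives
\[
I_a+N_a\le C(m_a+\epsilon).
\]
Now $m_0\le\ell^{-2}$ and $m_{a+1}\le\ell^{-2}N_a$. By induction, $m_{12}+I_{12}\le C\epsilon$.

Let $\omega=\omega_{12}$, $Y=(1-\omega)V=(1-\omega)\nabla u$ and $\tilde u=(1-\omega)u$. Then $|Y|\le2^{13}\ell$, $\int\rho|Y|^2\le C\epsilon$ and $|dY|\le s|\nabla\omega|$. Also $\|\nabla\omega\|^2\le\|s\nabla\omega\|^2\le4I_{12}$. We compute
\[
Y=\nabla\tilde u+u\nabla\omega,\qquad\tilde u-\diver Y=f+r,\qquad r:=\langle\nabla\omega,V\rangle-\omega f,
\]
and $\|r\|^2\le C\epsilon$. Thus $(1-\Delta)(\tilde u-Rf)=r+\diver(u\nabla\omega)$, and $\|\tilde u-Rf\|_{W^{1,2}}^2\le C\epsilon$. Since $\diver Y-\Delta Rf=\tilde u-Rf-r$, we obtain $\|Y-\nabla Rf\|_H^2\le C\epsilon$.

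\textbf{Step 2.} \emph{Families.}
We may assume that the family is finite. After repeating functions and splitting their coefficients, we may also assume $h_j\le1$. Let $\xi_j\in\{0,\pm1\}$ be independent symmetric random variables with $\mathbb E\xi_j^2=h_j$, and let $F=\sum\xi_jf_j$. At each point,
\[
\mathbb E\cosh F=\prod_j\big(1+h_j(\cosh f_j-1)\big)\le\exp\Big(\sum_jh_jf_j^2\Big)\le e.
\]
So the truncation $\bar F$ of $F$ at the levels $\pm\ell$ satisfies $\mathbb E\|F-\bar F\|^2\le Ce^{-\ell}$. Step 1, applied to $\bar F/\ell$, gives a random field $Y$ with $|Y|\le L$ and
\[
\mathbb E\|Y-\nabla RF\|_H^2\le C(\ell^2\epsilon+e^{-\ell})\le CL^{-12}.
\]
Put $Y_j=\mathbb E[\xi_jY]/h_j$. Then $|Y_j|\le L$, and $\nabla Rf_j=\mathbb E[\xi_j\nabla RF]/h_j$. Bessel's inequality gives
\[
\sum_jh_j\|Y_j-\nabla Rf_j\|_H^2\le CL^{-12},\qquad\sum_jh_j|Y_j|^2\le L^2\quad\text{on }M.
\]
The second bound implies $\sum h_j\int\rho|Y_j|^2\le L^2\kappa\le L^{-12}$.
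\end{proof}

\subsection{Two consequences}
From now on, $M_i$ denotes a sequence of manifolds with $\kappa\le L_i^{-14}$, where $L_i\to\infty$.

\begin{lemma}\label{lem:cut}
Let $f_i$ be Lipschitz functions with $|\nabla f_i|\le1+o(1)$, and let $0<\eta\le\frac12$. There are Lipschitz functions $\chi_i\ge0$ with $\|\chi_i\|_{W^{1,2}}\to0$ such that every curve $c$ in $\{\chi_i<1\}$ with endpoints $y,z$ satisfies
\[
|f_i(y)-f_i(z)|\le(1+2\eta)\operatorname{length}(c)+4\eta.
\]
\end{lemma}

\begin{proof}
We drop the index and put $b=(|\nabla f|-1)_+$. Apply Lemma \ref{lem:res} with $\ell=2$ and $\gamma=1/i$, and let $\omega$ rise from $0$ to $1$ on $[1+\eta,1+2\eta]$. On the support of $\omega$ we have $s-1\ge\eta s/2$, so
\[
\tau\int\diver(\omega V)\diver V=-\int\omega\langle V,\nabla u-\nabla f\rangle\le-\frac\eta4\int\omega s\phi+\frac1\eta\|b\|^2.
\]
Let $\tau\to0$ slowly. Then \eqref{eq:level} shows that $\omega(s)\to0$ in $W^{1,2}$, and also $\|u-f\|\to0$. Set
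\[
\chi=\max\big\{\omega(s),\ \min\{1,(|u-f|/\eta-1)_+\}\big\}.
\]
Since $s\le2$ where $\chi>\omega$, we have $|\nabla\chi|\le|\nabla\omega|+\eta^{-1}(3+b)\one_{\{|u-f|>\eta\}}$. Hence $\chi\to0$ in $W^{1,2}$. On $\{\chi<1\}$ we have $|\nabla u|\le1+2\eta$ and $|u-f|\le2\eta$.
\end{proof}

In the next lemma the underlying space may be any countable disjoint union of copies of $M_i$, each carrying a constant multiple of $m$. Norms and $Q$ are computed with this measure. A bounded sequence $f_i$ in $L^2$ is \emph{tame} if $Q(P_tf_i)\to0$ for every $t\ge0$. Tame sequences form a vector space. It is preserved by $P_t$ and, by dominated convergence, by $R_\tau$.

\begin{lemma}\label{lem:heat}
Let $f_i$ be tame.
\begin{enumerate}
\item[(a)] For $s,t>0$ we have $|\nabla P_{t+s}f_i|\le e^{-kt}P_t|\nabla P_sf_i|+o(1)$.
\item[(b)] If $0\le f_i\le1$ and $t,\sigma\in(0,1]$, then $z=P_tf_i+\sigma$ satisfies $\big|\nabla\sqrt{\log(4/z)}\big|\le Ct^{-1/2}+o(1)$.
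\item[(c)] If $0\le f_i\le1$ and $t\in(0,1]$, then $|\nabla P_tf_i|+|\nabla R_tf_i|\le Ct^{-1/2}+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g_i\in W^{1,2}$ be tame, and let $\tau\le1$ with $1+k\tau>0$. The field $\nabla R_\tau g_i$ minimizes
\[
\mathcal J(Y)=\|Y-\nabla g_i\|^2+\tau\|dY\|^2+\tau\|\diver Y\|^2.
\]
Let $Y_i$ minimize $\mathcal J(Y)+\tau\int\rho|Y|^2$. Expanding $\mathcal J$ at its minimum gives
\[
\|Y_i-\nabla R_\tau g_i\|^2\le Q\big((1-\Delta)R_\tau g_i\big)=Q\big(R_\tau g_i+\tau^{-1}(g_i-R_\tau g_i)\big)\to0.
\]
We have $Y_i+\tau(\nabla^*\nabla+\Ric+\rho)Y_i=\nabla g_i$ and $\Ric+\rho\ge k$. Kato's inequality \cite{HSU} therefore gives
\[
|\nabla R_\tau g_i|\le(1+k\tau-\tau\Delta)^{-1}|\nabla g_i|+o(1).
\]
Iterate this $N$ times with $\tau=t/N$, starting from $g_i=P_sf_i$, and let $N\to\infty$. By the spectral theorem, the operators on both sides converge in norm, uniformly in $i$.

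(b) We use the semigroup proof \cite{BL} of Hamilton's estimate \cite{Ham}. With $z_s=P_sf_i+\sigma\le2$,
\[
z\log\frac2z\ge P_t(z_0\log z_0)-z\log z=\int_0^tP_s\Big(\frac{|\nabla z_{t-s}|^2}{z_{t-s}}\Big)ds\ge\frac1z\int_0^t\big(P_s|\nabla z_{t-s}|\big)^2ds.
\]
By (a), $|\nabla z|\le CP_s|\nabla z_{t-s}|+o(1)$. Averaging over $0<s<t/2$ and using dominated convergence gives $|\nabla z|\le Ct^{-1/2}z\sqrt{\log(2/z)}+o(1)$.

(c) For $P_t$ take $\sigma=1$ in (b). Applying this to $P_{s-1}f_i$ gives $|\nabla P_sf_i|\le C+o(1)$ for $s\ge1$. Now use $R_t=\int_0^\infty e^{-s}P_{st}\,ds$.
\end{proof}

\section{Volume Comparison}\label{sec:vol}

\subsection{Partitions of unity at every scale}

\begin{definition}
A \emph{system} is a countable family of nonzero Lipschitz functions $\psi_j:M\to[0,1]$ and numbers $h_j>0$ such that
\[
\sum_jh_j\psi_j^2\le1,\qquad\sum_jh_j\one_{\{\psi_j>0\}}\le C_0.
\]
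Here $C_0\ge32$ is a dimensional constant, fixed in Proposition \ref{prop:scales}. We abbreviate $\sum_jh_j\int F_j\,dm$ to $\iint F$. The \emph{mass} of the system is $\iint\psi^2$, and its \emph{energy} is $\iint|\nabla\psi|^2$.
\end{definition}

\begin{lemma}\label{lem:step}
Let $L\ge2$ and $\kappa\le L^{-14}$, and consider a system of energy at most $T\ge1$. Then the functions $\tilde\psi_j=\big((R\psi_j^2)^{1/2}-L^{-1/2}\big)_+$ satisfy
\[
\iint|\nabla\tilde\psi|^2\le C\sqrt T,\qquad\iint\tilde\psi^2\ge\iint\psi^2-\frac{CT}{\log^2L}.
\]
\end{lemma}

\begin{proof}
We omit the index $j$ and write $f=\psi^2$, $v=Rf$, $\sigma=1/L$ and $z=v+\sigma$. Note that $\iint v=\iint f\le1$. Testing $v-\Delta v=f$ against $\psi^2/z$ and against $\min\{v,\sigma\}$ gives
\begin{equation}\label{eq:picone}
\iint\frac{f^2}z\le\iint\big(\psi^2+|\nabla\psi|^2\big)\le2T,\qquad\iint_{\{v\le\sigma\}}|\nabla v|^2\le\sigma.
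\end{equation}
By Theorem \ref{thm:trunc} there are fields $Y$ with $|Y|\le L$ such that $\mathbf e=|Y-\nabla v|+|dY|+|\diver Y-\Delta v|$ satisfies
\[
\iint\big(\mathbf e^2+\rho|Y|^2\big)\le CL^{-12}.
\]
In particular $\iint(|Y|^2+(\Delta v)^2)\le C$.

Let $W=Y/z$, $w=|W|^2$ and $q=\Delta v/z$. Since $1/L\le z\le2$,
\[
|dW|+|\diver W-(q-w)|\le2L^3\mathbf e,\qquad|\langle W,\nabla z\rangle-zw|\le L^2\mathbf e,\qquad|q|+w\le L^3(|\Delta v|+|Y|).
\]
Apply \eqref{eq:boch} to $W$ with $\varphi=z$. Replace $\diver W$ by $q-w$ and $\langle W,\nabla z\rangle$ by $zw$. The resulting errors and the last line of \eqref{eq:boch} add up to at most
\[
CL^6\iint\mathbf e\,\big(\mathbf e+|Y|+|\Delta v|\big)+L\iint\rho|Y|^2\le C.
\]
We obtain
\[
\frac1n\iint z(q-w)^2\le\iint z\big(q^2-\tfrac12qw+|k|w\big)+C.
\]
So the finite number $B=\iint zw^2$ is at most $C\iint z(q^2+w)+C$. By \eqref{eq:picone}, $\iint zq^2\le\iint(v+f^2/z)\le3T$. The set $\{v\le\sigma\}$ contributes at most $C$ to $\iint zw$, again by \eqref{eq:picone}. Its complement, where $z\le2v$, contributes at most $\sqrt{2B}$. Hence $B\le CT$.

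On $\{v>\sigma\}$ we have $|\nabla v|^2/v\le6\sqrt{vz}\,w+2L\mathbf e^2$. For every bounded family of functions $\vartheta\ge0$ it follows that
\begin{equation}\label{eq:fisher}
\iint_{\{v>\sigma\}}\vartheta\,\frac{|\nabla v|^2}v\le C\Big(T\iint\vartheta^2v\Big)^{1/2}+CL^{-11}\sup\vartheta.
\end{equation}
The choice $\vartheta=1$ gives the energy estimate.

Next let $\vartheta=-\log\max\{v,\sigma\}$. Since $0\le\vartheta\le\log(2f/z)-\log f$ where $f>0$, we have $f\vartheta^2\le4f^2/z+2\cdot\one_{\{f>0\}}$. Thus $\iint f\vartheta^2\le CT$. Testing the equation against $\vartheta^2$ and using \eqref{eq:fisher}, we get
\[
\iint v\vartheta^2=\iint f\vartheta^2+2\iint_{\{v>\sigma\}}\vartheta\,\frac{|\nabla v|^2}v\le CT+C\Big(T\iint v\vartheta^2\Big)^{1/2}.
\]
So $\iint v\vartheta^2\le CT$. Where $v\le\sqrt\sigma$ we have $\vartheta\ge\frac12\log L$, and elsewhere $v-\tilde\psi^2\le2\sigma^{1/4}v$. This gives the estimate for the mass.
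\end{proof}

\begin{proposition}\label{prop:scales}
Let $\kappa\le1$ and $t=2^{-l}$ with $l\ge14$. There is a system of mass at least $1-C/l$ and energy at most $C/t$ with the following property. For every weight $b$ there are points $c_j\in M$ such that
\begin{equation}\label{eq:radius}
\sum_jh_j\int\psi_j^2\,d_b(c_j,\cdot)\le C\sqrt t\,\|1+b\|.
\end{equation}
\end{proposition}

\begin{proof}
If $t$ is small enough, depending on $M$, the balls of radius $\sqrt t$ are almost Euclidean. Take $h_j=1$ and a standard partition of unity $\sum\psi_j^2=1$ subordinate to such balls $B_j$. We can arrange overlap at most $C_0(n)$ and $|\nabla\psi_j|\le C/\sqrt t$. Averaging over segments in normal coordinates gives points $c_j$ with $\int_{B_j}d_b(c_j,\cdot)\le C\sqrt t\int_{B_j}(1+b)$. This proves the proposition for such $t$.

We now pass from $t=2^{-l}$ to $2t$. Suppose that we have a system of energy at most $T_0/t$. For the metric $g/t$ and the constant $tK$, the curvature defect is $t\rho$. So Lemma \ref{lem:step} applies to this metric with $L=2^{l/14}$. With $v_j=R_t\psi_j^2$ and $\sigma=1/L$, the functions $\tilde\psi_j=(\sqrt{v_j}-\sqrt\sigma)_+$ have energy at most $C\sqrt{T_0}/t$. The loss of mass is at most $CT_0/l^2$, and $\sum h_j\tilde\psi_j^2\le\sum h_jv_j\le1$.

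Let $F_j=d_b(c_j,\cdot)$ and $\gamma(v)=(1-\sqrt{\sigma/v})_+^2$. The function $\gamma$ is nondecreasing and at most $1$. It satisfies $\gamma(v)v=\tilde\psi^2$ and $\gamma(v)|\nabla v|\le2\tilde\psi|\nabla\tilde\psi|$. Testing $v-t\Delta v=\psi^2$ against $F\gamma(v)$ gives
\begin{equation}\label{eq:move}
\iint F\tilde\psi^2-\iint F\psi^2\le2t\iint(1+b)\tilde\psi|\nabla\tilde\psi|\le CT_0^{1/4}\sqrt t\,\|1+b\|.
\end{equation}

To recover a system we split each $\tilde\psi_j$ according to its size. Let $\Theta(x)=x|\sin(\frac\pi2\log_2x)|$ on $[\frac14,1]$ and $\Theta=0$ elsewhere. For $x>0$,
\[
\sum_{a\in\mathbb Z}4^{-a}\Theta(2^ax)^2=x^2,\qquad\sum_{a\in\mathbb Z}4^{-a}\one_{\{\Theta(2^ax)>0\}}\le32x^2,
\]
and each sum has at most two nonzero terms. The nonzero functions among $\Theta(2^a\tilde\psi_j)$, with coefficients $4^{-a}h_j$ and centers $c_j$, therefore form a system. The splitting preserves the mass and the left side of \eqref{eq:radius}, and the new energy is at most $C\sqrt{T_0}/t$. This is at most $T_0/(2t)$ if $T_0$ is a sufficiently large constant.

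We can thus iterate. The losses of mass sum to at most $C/l$, and the errors in \eqref{eq:move} form a geometric series.
\end{proof}

\subsection{Comparison of balls}

\begin{theorem}\label{thm:vol}
There are weights $a_i$ on $M_i$ with $\|a_i\|\to0$, and constants $A_\eta$ for $0<\eta<1$, with the following property. For any weights $b_i$ with $\|b_i\|\le1$, there are sets $T_i$ with $m(T_i)\ge1-\eta$ such that, for every $r>0$ and all sufficiently large $i$,
\[
m\big(B_{a_i}(x,r)\big)\le e^{A_\eta(1+r^2)}\,m\big(B_{b_i}(x,\eta)\big)\qquad\text{for all }x\in T_i.
\]
\end{theorem}

\begin{proof}
It is enough to construct $a_i$ for one value of $\eta$. One then adds the weights for $\eta=\frac12,\dots,\frac1{l_i}$, where $l_i\to\infty$ slowly.

Take the system of Proposition \ref{prop:scales} on $M_i$, and put $f_j=\psi_j^2$ and $V_j=\int f_j$. Each $x$ defines a measure $p_x(j)=h_jf_j(x)$ on the index set, of total mass at most $1$. Let $V(x)$ be the smallest median of $j\mapsto V_j$ for this measure. Call $j$ \emph{close} to $x$ if the ball $B_{b_i}(c_j,\eta/2)$ contains $x$ and carries at least half of $\int f_j$. Call $j$ \emph{thick} at $x$ if $P_sf_j(x)\ge c$. By \eqref{eq:radius}, and since $\iint|f-P_sf|^2\le Cs/t$,
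\[
\int p_x(\text{not close})\,dm\le\frac{C\sqrt t}\eta,\qquad\int p_x(\text{not thick})\,dm\le2C_0c+\frac{Cs}{c^2t}.
\]
Choose $t$, then $c$, then $s$, depending only on $n,K,\eta$, so that these two bounds and the missing mass are at most $\eta/100$. Outside a set of measure $3\eta/10$, the measure $p_x$ then has mass at least $\frac9{10}$, and it gives mass at most $\frac1{10}$ to each of the two exceptional sets of indices.

At such a point $x$ there is a close index with $V_j\ge V(x)$. Hence
\begin{equation}\label{eq:lower}
m\big(B_{b_i}(x,\eta)\big)\ge V(x)/2.
\end{equation}
Moreover, the set $I(x)$ of thick indices with $V_j\le V(x)$ satisfies $\sum_{j\in I(x)}h_j\ge\frac13$. Note that $I(x)$ does not depend on $b_i$.

Regard $(f_j)$ as one function on the disjoint union of the spaces $(M_i,h_jm)$. Since $\sum h_j(P_{t'}f_j)^2\le1$ for all $t'\ge0$, it is tame by Theorem \ref{thm:trunc}. Put
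\[
H_j=\sqrt{\log\frac4{P_sf_j+\sigma_i}},\qquad e_j=\big(|\nabla H_j|-\Lambda\big)_+,\qquad\Lambda=Cs^{-1/2}\ge1.
\]
By Lemma \ref{lem:heat}(b), $\iint e^2\to0$ if $\sigma_i\to0$ slowly.

Select each index independently with probability $1-\exp(-N_ih_j)$, where $N_i\to\infty$ slowly. The expected sum of $\|e_j\|^2$ over the selected indices is at most $N_i\iint e^2\to0$. If $\sum_{I(x)}h_j\ge\frac13$, the probability that no index of $I(x)$ is selected is at most $e^{-N_i/3}$. So there is a finite set of indices for which $\sum\|e_j\|^2\to0$, and which meets $I(x)$ for all such $x$ outside a set of measure tending to zero. Let $a_i$ be the maximum of the corresponding $e_j$.

Let $j\in I(x)$ belong to this finite set. Then $H_j$ is $\Lambda$-Lipschitz for $d_{a_i}$, and $H_j(x)^2\le\log(4/c)$. For fixed $r$ and large $i$ it follows that $P_sf_j\ge e^{-A(1+r^2)}$ on $B_{a_i}(x,r)$, where $A=A(c,\Lambda)$. Since $\int P_sf_j=V_j\le V(x)$, this ball has measure at most $e^{A(1+r^2)}V(x)$. Combine this with \eqref{eq:lower}.
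\end{proof}

\section{Limits at Typical Points}\label{sec:limit}

\subsection{An extremal weight}
For a weight $b$ on $M_i$ define
\[
\cV_i(b)=\sum_{l\ge1}2^{-l}\int_{M_i}\fint_{B_{a_i}(y,l)}e^{-d_b(y,z)}\,dm(z)\,dm(y).
\]
This lies in $[0,1]$ and is nonincreasing in $b$. Let $\cV_*$ be the infimum of $\liminf\cV_i(b_i)$ over all weights $b_i\ge a_i$ with $\|b_i\|\to0$. By a diagonal argument we may pass to a subsequence and fix such weights with $\cV_i(b_i)\to\cV_*$. Then, also along any further subsequence,
\begin{equation}\label{eq:extremal}
\cV_i(b_i)-\cV_i(b_i+e_i)\to0\qquad\text{for all weights }e_i\text{ with }\|e_i\|\to0.
\end{equation}
We write $d_i=d_{b_i}$ and $B=B_{b_i}$. Given points $x_i\in M_i$, we put $\mu_i=m/m(B(x_i,1))$.

A property of sequences $x_i\in M_i$ is \emph{typical} if, for each $\delta>0$, there are Borel sets $T_i$ with $m(T_i)\ge1-\delta$ such that every sequence $x_i\in T_i$ has the property. A countable conjunction of typical properties is typical.

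\begin{lemma}\label{lem:typical}
If $g_i\ge0$ and $\int g_i\,dm\to0$, then typically
\begin{equation}\label{eq:local}
\int_{B(x_i,r)}g_i\,d\mu_i\to0\qquad\text{for all }r.
\end{equation}
Moreover, $(M_i,d_i,\mu_i,x_i)$ typically satisfies (P1) and the following three properties.
\begin{enumerate}
\item[(P2)] $b_i\to0$ in $L^2(B(x_i,r),\mu_i)$ for all $r$.
\item[(P3)] If $|f_i|\le\one_{B(x_i,r)}$ for some $r$, then $L_i^{10}Q_{L_i}(f_i)\to0$, where $Q_{L_i}$ is computed with $\mu_i$.
\item[(P4)] If weights $e_i$ tend to $0$ in $L^2(B(x_i,r),\mu_i)$ for all $r$, then $d_{b_i+e_i}-d_i\to0$ in $\mu_i\otimes\mu_i$-measure on $B(x_i,r)^2$ for all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The volume bounds in (P1) follow from Theorem \ref{thm:vol}. By \eqref{eq:cover}, for $g\ge0$ and $\theta>0$ the inequality $\int_{B(x,r)}g\,dm\le\theta\,m(B(x,2r))$ holds outside a set of measure $\theta^{-1}\int g\,dm$. This gives \eqref{eq:local} and (P2).

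Apply the same inequality to the indicator of $\{y:m(B(y,r+1))>N\,m(B(y,\eta/2))\}$. By Theorem \ref{thm:vol}, this set has arbitrarily small measure when $N$ and $i$ are large. The other points $y\in B(x_i,r)$ satisfy $\mu_i(B(y,\eta/2))\ge1/N$, so an $\eta$-separated set of them has bounded cardinality. This completes (P1).

For (P3), consider the points $x$ for which some $f$ with $|f|\le\one_{B(x,r)}$ has $Q_{L_i}(f)>L_i^{-11}m(B(x,2r))$, computed with $m$. Choose $x_a$ among them as in \eqref{eq:cover}. The corresponding functions are carried by disjoint balls, so Theorem \ref{thm:trunc} gives $\sum_am(B(x_a,2r))\le C/L_i$.

For (P4), fix an integer $r\ge1$ and numbers $\eta,N>0$. Let $S_i(\theta)$ be the set of points $x$ with $m(B_{a_i}(x,3r))\le N\,m(B(x,r))$ for which some weight $e$ satisfies
\[
\int e^2dm\le\theta\,m(B(x,r)),\qquad(m\otimes m)\big(B(x,r)^2\cap\{d_{b_i+e}>d_i+\eta\}\big)>\eta\,m(B(x,r))^2.
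\]
Choose $x_a\in S_i(\theta)$ as in \eqref{eq:cover}, and let $e$ be the maximum of the corresponding weights. Then $\|e\|^2\le\theta$. The term $l=2r$ of $\cV_i$ shows that
\[
\cV_i(b_i)-\cV_i(b_i+e)\ge c(r,\eta,N)\sum_am(B(x_a,2r)).
\]
By \eqref{eq:extremal}, the upper limit in $i$ of the outer measure of $S_i(\theta)$ tends to zero with $\theta$. Together with Theorem \ref{thm:vol}, this proves (P4) for weights with $\int e_i^2d\mu_i\to0$. In general, multiply $e_i$ by a cutoff that equals $1$ on $B(x_i,3r+1)$ and has bounded support. This suffices, because curves of $d_i$-length at most $2r+1$ that start in $B(x_i,r)$ stay in that ball.
\end{proof}

\subsection{The limit is an RCD space}
Fix $x_i$ with (P1)--(P4). Pass to a subsequence that converges to $(X,d,\mu,x)$ inside a space $Z$. In this subsection all norms on $M_i$ refer to $\mu_i$, and ``on balls'' means on $B(x_i,r)$ for each $r$.

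\begin{lemma}\label{lem:AA}
Let $f_i\in C^1(M_i)$ be uniformly bounded, and let $g\ge0$ be a bounded Lipschitz function on $Z$. Suppose that $(|\nabla f_i|-g)_+\to0$ in $L^2$ on balls. Then there is a bounded Lipschitz function $f$ on $Z$ such that, along a subsequence, $f_i-f\to0$ in $L^2$ on balls. On $X$, its Lipschitz constant is at most $\sup g$, and $\lip f\le g$.
\end{lemma}

\begin{proof}
Put $e_i=(|\nabla f_i|-g)_+/\eta_i$, where $\eta_i\to0$ slowly, and $d_i'=d_{b_i+e_i}$. Then $|\nabla f_i|\le(g+\eta_i)(1+e_i)$. Integrating along a shortest curve for $d_i'$ gives
\[
|f_i(y)-f_i(z)|\le\Big(\min\big\{\sup g,\ g(y)+\Lip(g)\,d_i'(y,z)\big\}+\eta_i\Big)d_i'(y,z).
\]
Let $\nu$ be a subsequential limit of the measures $(\mathrm{id},f_i)_\#\mu_i$ on $Z\times\mathbb R$. By (P4), any two points of $\operatorname{supp}\nu$ satisfy the corresponding inequality with $d$ in place of $d_i'$ and without $\eta_i$. So $\operatorname{supp}\nu$ is the graph of a function $f$ on $X$ with the stated bounds. Extend $f$ to $Z$. Testing the convergence against the function $(y,s)\mapsto|s-f(y)|^2$, multiplied by a cutoff, finishes the proof.
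\end{proof}

Call a sequence $f_i$ \emph{confined} if, for every $\eta>0$, there are $r$ and functions $f_i'$ with $|f_i'|\le r\one_{B(x_i,r)}$ and $\limsup\|f_i-f_i'\|\le\eta$. Strongly convergent sequences are confined.

\begin{lemma}\label{lem:confined}
Let $f_i$ be confined and $t>0$. Then $f_i$ is tame, $|\nabla P_tf_i|$ is confined, and both $P_tf_i$ and $R_tf_i$ have strongly convergent subsequences.
\end{lemma}

\begin{proof}
By linearity and approximation we may assume $0\le f_i\le\one_{B(x_i,r)}$. Let $v=P_tf_i$ and $\zeta=\min\{1,(d_i(x_i,\cdot)-r)_+/N\}$. Then
\[
\frac d{dt}\|\zeta v\|^2\le2\|v\nabla\zeta\|^2,\qquad\|\zeta\nabla v\|^2\le2\|\zeta v\|\,\|\Delta v\|+4\|v\nabla\zeta\|^2.
\]
By (P2), $N\|v\nabla\zeta\|$ is at most $\|f_i\|$ plus an error that tends to zero uniformly in $t$. Letting $N\to\infty$ and using Lemma \ref{lem:heat}(c) for the gradient, we conclude in the following order. First, $P_tf_i$ is confined. By (P3), $Q$ tends to zero on confined sequences, so $f_i$ is tame. Hence $|\nabla P_tf_i|$ is bounded up to $o(1)$, and it is confined. Lemma \ref{lem:AA} now gives the compactness of $P_tf_i$. Finally, $\|R_t-P_sR_t\|\to0$ uniformly in $i$ as $s\to0$, and $R_tf_i$ is confined. This gives the compactness of $R_tf_i$.
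\end{proof}

\begin{proposition}\label{prop:limit}
The space $(X,d,\mu)$ is $\RCD(k,n)$. If $f_i\to f$ strongly, then $P_tf_i\to P_tf$ and $R_tf_i\to R_tf$ strongly, where the limit operators are those of $X$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The limit semigroup.}
Apply Lemma \ref{lem:confined} to a countable subset of $\Lip_{bs}(Z)$ that is dense in $L^2(\mu)$. After passing to a subsequence, we obtain a symmetric sub-Markovian semigroup $P_t$ on $L^2(\mu)$ such that $P_tf_i\to P_tf$ whenever $f_i\to f$ strongly.

For $f\in\Lip_{bs}(Z)$ we have $|\nabla f|\le(1+b_i)\lip_af$ on $M_i$. By (P2),
\begin{equation}\label{eq:limsup}
\limsup_i\int|\nabla f|^2d\mu_i\le\int(\lip_af)^2d\mu.
\end{equation}
Hence $P_t$ is strongly continuous. Let $\cE$ be its quadratic form. By the Stone--Weierstrass theorem, the convergence extends to all continuous functions of the generator that vanish at infinity. In particular the resolvents converge, and $\|\nabla P_tf_i\|^2\to\cE(P_tf)$. So $\cE(f)\le\liminf\|\nabla f_i\|^2$. By \eqref{eq:limsup}, $\cE$ is at most the Cheeger energy.

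\textbf{Step 2.} \emph{The form $\cE$ is the Cheeger energy.}
Let $f\in\Lip_{bs}(Z)$ and $0<s<t$. On $M_i$ put $v_i=P_tf$ and $g_i=e^{-ks}P_s|\nabla P_{t-s}f|$, and let $v$ be the limit of $v_i$. The sequence $|\nabla P_{t-s}f|$ is confined, and it is uniformly bounded up to $o(1)$. By Lemmas \ref{lem:heat}(c) and \ref{lem:AA}, a subsequence of $g_i$ converges strongly to a bounded Lipschitz function $g\ge0$. Lemma \ref{lem:heat}(a) gives $|\nabla v_i|\le g_i+o(1)$. Thus $v$ is Lipschitz with $\lip v\le g$, and
\[
\int|\nabla v|^2d\mu\le\|g\|^2\le e^{-2ks}\cE(P_{t-s}f).
\]
Letting $s\to0$ gives $\int|\nabla P_tf|^2d\mu\le\cE(P_tf)$. By lower semicontinuity this holds for all $f\in L^2$. Letting $t\to0$ shows that the Cheeger energy equals $\cE$. In particular it is quadratic.

The inequalities $|\nabla v_i|\le g_i+o(1)$ and $|\nabla v|\le g$ also show that $\limsup\|g_i-|\nabla v_i|\|^2$ and $\|g-|\nabla v|\|^2$ are at most $\|g\|^2-\cE(v)$. This tends to zero with $s$, so $|\nabla v_i|\to|\nabla v|$ strongly. Since $\|\nabla P_th\|^2\le\|h\|^2/t$ and $\|\nabla(h-P_th)\|^2\le t\|\Delta h\|^2$, approximation gives the following:
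\begin{equation}\label{eq:strong}
\text{if }v_i\to v\text{ strongly and }\|\Delta v_i\|\text{ is bounded, then }|\nabla v_i|\to|\nabla v|\text{ strongly}.
\end{equation}

\textbf{Step 3.} \emph{Lipschitz representatives.}
By \eqref{eq:strong}, Lemma \ref{lem:heat}(a) passes to the limit. Letting $s\to0$ there gives $|\nabla P_tf|\le e^{-kt}P_t|\nabla f|$ for $f\in W^{1,2}(X)$. Suppose that $|\nabla f|\le1$. By truncation we may assume that $f$ is bounded, and we choose uniformly bounded $f_i\to f$. Then $|\nabla P_tf_i|\le e^{-kt}+o(1)$ by \eqref{eq:strong}. By Lemma \ref{lem:AA}, $P_tf$ is $e^{-kt}$-Lipschitz. Now let $t\to0$.

\textbf{Step 4.} \emph{The Bochner inequality.}
Let $f,h\in\Lip_{bs}(Z)$ with $|f|\le1$ and $h\ge0$. On $M_i$ put $v_i=Rf$ and $\varphi_i=R_\tau h$. These functions and their Laplacians are uniformly bounded and converge strongly. By (P3) there are fields with $|Y_i|\le L_i$ and $\|Y_i-\nabla v_i\|_H^2+\int\rho|Y_i|^2d\mu_i\le L_i^{-10}$. Apply \eqref{eq:boch} to $Y_i$ and $\varphi_i$. Its last line is $O(L_i^{-4})$. After we bound $|\nabla Y_i|^2$ below by $(\diver Y_i)^2/n$, replacing $Y_i$ by $\nabla v_i$ also costs $O(L_i^{-4})$. By \eqref{eq:strong} and polarization we can pass to the limit:
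\[
\int\varphi\Big(\tfrac1n(\Delta v)^2+k|\nabla v|^2\Big)d\mu\le\int\Big(\varphi(\Delta v)^2+\Delta v\,\langle\nabla v,\nabla\varphi\rangle+\tfrac12|\nabla v|^2\Delta\varphi\Big)d\mu.
\]
Since $\Delta v=v-f\in W^{1,2}\cap L^\infty$, an integration by parts gives \eqref{eq:BE} for $v=Rf$ and $\varphi=R_\tau h$.

Lipschitz functions with bounded support are dense in the Hilbert space $W^{1,2}(X)$, so this covers every admissible $v$. By bounded approximation, $h$ may be any nonnegative function in $L^2\cap L^\infty$. Take for $h$ an admissible test function and let $\tau\to0$. This proves \eqref{eq:BE}. The growth condition follows from (P1).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

It remains to replace the weight by a cut.

\begin{lemma}\label{lem:excise}
There are smooth functions $\chi_i\ge0$ with $\|\chi_i\|_{W^{1,2}(m)}\to0$, numbers $\eta_i\to0$, and sets $S_i$ with $m(S_i)\to1$, with the following property. Every curve in $\{\chi_i<1\}$ from a point $y\in S_i$ to any point $z$ has length at least $\min\{d_i(y,z),1/\eta_i\}-\eta_i$.
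\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and put $r=\eta^{-1/2}$. By Theorem \ref{thm:vol} there are an integer $N$ and sets $T_i$ with $m(T_i)\ge1-\eta$ such that $m(B(y,4r+1))\le N\,m(B(y,\eta))$ for $y\in T_i$ and large $i$. Take a maximal $2\eta$-separated subset of $T_i$. The ball of radius $2r$ about any of its points contains at most $N$ of its points. We can therefore divide it into $N$ classes, each of which is $2r$-separated.

For each class, let $f$ be the minimum of $r$ and the $d_i$-distance to that class. Since $|\nabla f|\le1+b_i$, Lemma \ref{lem:cut} applies. Let $\chi_i$ be the sum of the $N$ resulting functions.

Let $y\in T_i$, and choose a point $y'$ of the separated set with $d_i(y,y')<2\eta$. The function $f$ of its class equals $d_i(y',\cdot)$ on $B(y',r)$. Given a curve $c$ in $\{\chi_i<1\}$ from $y$ to $z$, stop it if it leaves this ball. We obtain
\[
(1+2\eta)\operatorname{length}(c)+8\eta\ge\min\{d_i(y,z),r\}.
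\]
Now let $\eta\to0$ slowly. Finally, replace $\chi_i$ by a smooth nonnegative function that is close to $2\chi_i$ uniformly and in $W^{1,2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails, for some $\delta$, on a sequence $M_i$ with $\kappa\to0$. Pass to the subsequence of Section \ref{sec:limit}. By the coarea formula there is a regular value $c_i\in(\frac12,1)$ of $\chi_i$ such that $\Omega_i=\{\chi_i\le c_i\}$ satisfies $\area(\partial\Omega_i)/\vol(M_i)\to0$. The test function $2\chi_i$ shows that $\capa(M_i\setminus\Omega_i)/\vol(M_i)\to0$.

Let $e_i=N_i|\nabla\chi_i|$, where $N_i\to\infty$ so slowly that $\|e_i\|\to0$, and put $d_i'=d_{b_i+e_i}$. A curve of $d_i'$-length less than $N_i/4$ that starts in $\{\chi_i<\frac14\}$ stays in $\Omega_i$. Hence
\begin{equation}\label{eq:sandwich}
\min\{d_i(y,z),1/\eta_i\}-\eta_i\le d_{\Omega_i}(y,z)\le d_i'(y,z).
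\end{equation}
The first inequality holds for $y\in S_i\cap\Omega_i$ and all $z\in\Omega_i$. The second holds if $\chi_i(y)<\frac14$ and $d_i'(y,z)<N_i/4$.

By Lemma \ref{lem:typical}, and Theorem \ref{thm:vol} for the weights $b_i+e_i$, the following properties of $x_i$ are typical:
\begin{itemize}
\item (P1)--(P4) hold;
\item $x_i\in S_i$ and $\chi_i(x_i)<\frac14$ for large $i$;
\item $\chi_i$, $e_i$ and $\one_{M_i\setminus S_i}$ tend to zero in $L^2(\mu_i)$ on balls;
\item $\liminf\mu_i(B_{b_i+e_i}(x_i,\eta))>0$ for every $\eta>0$.
\end{itemize}
For such a sequence, (P4) and \eqref{eq:sandwich} give $d_{\Omega_i}-d_i\to0$ in measure on $B(x_i,r)^2$. The last property and the triangle inequality give $d_{\Omega_i}(x_i,\cdot)-d_i(x_i,\cdot)\to0$ in measure on balls. Also $B_{\Omega_i}(x_i,r)\subset B(x_i,r+1)$ for large $i$.

The distributions of distance matrices for $d_{\Omega_i}$ and for $d_i$ therefore have the same limits. By Proposition \ref{prop:limit}, every subsequential limit space is $\RCD(k,n)$. Its unit sphere is a null set, so $\mu_i(B_{\Omega_i}(x_i,1))\to1$. Thus $\mathbf d((\Omega_i)_{x_i},\cR)\to0$ typically.

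By a diagonal argument there are Borel sets $G_i\subset\Omega_i$ with
\begin{equation}\label{eq:G}
m(G_i)\to1,\qquad\sup_{x\in G_i}\mathbf d\big((\Omega_i)_x,\cR\big)\to0.
\end{equation}
This contradicts the choice of $M_i$.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

A cluster may carry small appendages that support eigenfunctions of low energy. We remove them by minimizing a perimeter functional.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose that the theorem fails on a sequence $M_i$ with $\kappa\to0$, and keep the notation of Section \ref{sec:main}. For large $i$ choose $T_i\subset G_i$ with $m(T_i)\ge1-\delta/2$, such that all sequences $x_i\in T_i$ have the typical properties listed there and satisfy $\mu_i(B(x_i,r)\setminus G_i)\to0$ for all $r$. Let $G$ be the union of the clusters of $G_i$ that meet $T_i$. We show that $\Omega_i$ and $G$ satisfy (i) and (ii) for large $i$. We pass to subsequences freely.

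\textbf{Step 1.} \emph{The diameter.}
If (ii) fails, there are $x_i,y_i\in G_i$ whose $d_{\Omega_i}$-distance lies between $\pi/\sqrt K+\delta$ and $\pi/\sqrt K+\delta+1$. By \eqref{eq:G}, the spaces based at $y_i$ subconverge. So $\vol B_{\Omega_i}(y_i,\delta/2)$ is at least a fixed multiple of $\vol B_{\Omega_i}(x_i,1)$. The limit based at $x_i$ then has diameter greater than $\pi/\sqrt K$, which is impossible.

\textbf{Step 2.} \emph{Isolating a cluster.}
Let $\Gamma_i$ be a cluster of diameter at most $D$ for which (i) fails. Choose $x_i\in\Gamma_i\cap T_i$, and let $X$ be the limit space. From now on integrals and perimeters are computed with $\mu_i$.

The space $X$ is geodesic and $\mu$ has full support, while $G_i$ has asymptotically full measure on balls. Choosing chains in $G_i$ near geodesics of $X$, we see that $\mu_i(B(x_i,r)\setminus\Gamma_i)\to0$ for all $r$. Hence $\diam X\le D$, and $\lambda_1(X)\ge\lambda:=\lambda_1(n,K,D)$.

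The function $\zeta_i=\min\{1,\max\{2\delta^{-1}d_{\Omega_i}(\Gamma_i,\cdot),2\chi_i\}\}$, extended by $1$ outside $\Omega_i$, is Lipschitz. It equals $1$ outside $B(x_i,D+2)$, and $\int|\nabla\zeta_i|\to0$. By the coarea formula, some sublevel set $U_i$ at a level in $(\frac12,1)$ satisfies $\Per(U_i)\to0$. It lies in the $\delta/2$-neighborhood of $\Gamma_i$, and $\mu_i(U_i\triangle\Gamma_i)\to0$.

\textbf{Step 3.} \emph{An estimate for BV functions.}
Let $|f_i|\le\one_{U_i}$ and $|Df_i|\le g_i\mu_i+\nu_i$, with $\|g_i\|$ and $\nu_i(M_i)$ bounded. We claim that, for fixed $\tau\le1$,
\begin{equation}\label{eq:BV}
I_i:=\frac1\tau\int f_i(f_i-R_\tau f_i)\le\|g_i\|^2+C_1\tau^{-1/2}\nu_i(M_i)+o(1),
\end{equation}
where $C_1=C_1(n,K)$.

Since $f_i$ is tame, there are smooth fields with $\|Y_i-\nabla R_\tau f_i\|_H^2+\int\rho|Y_i|^2\to0$. By \eqref{eq:boch} with $\varphi=1$, the norms $\|\nabla Y_i\|$ are bounded. Lemma \ref{lem:heat}(c), applied to the positive and negative parts of $f_i$, gives $\mu_i\{|Y_i|>N\}\to0$ for some $N=C\tau^{-1/2}$. So $\tilde Y_i=Y_i\min\{1,N/|Y_i|\}$ satisfies $\diver\tilde Y_i-\diver Y_i\to0$ in $L^1$. Therefore
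\[
I_i=-\int f_i\diver\tilde Y_i+o(1)\le\|\nabla R_\tau f_i\|\,\|g_i\|+N\nu_i(M_i)+o(1).
\]
The spectral theorem gives $\|\nabla R_\tau f_i\|^2\le I_i$, and \eqref{eq:BV} follows.

If $f_i\to f$ weakly, then $R_\tau f_i\to R_\tau f$ strongly, by Lemma \ref{lem:confined} and Proposition \ref{prop:limit}. In that case $\int f_iR_\tau f_i\to\int fR_\tau f\,d\mu$.

\textbf{Step 4.} \emph{The set $E_i$.}
Choose $\Lambda>2\sqrt\lambda$ with $(1-2\sqrt\lambda/\Lambda)^2>\alpha$, and $\tau\le1$ with $4C_1\Lambda\sqrt\tau\le1$. Since $R_\tau$ is compact on $L^2(X)$, there is $\theta_0>0$ such that $\int fR_\tau f\,d\mu\le\frac12\int f\,d\mu$ whenever $0\le f\le1$ and $\int f\,d\mu\le\theta_0$. Applying \eqref{eq:BV} to indicator functions, we find that
\begin{equation}\label{eq:iso}
\liminf\Per(F_i)\ge2\Lambda\theta\qquad\text{if }F_i\subset U_i\text{ and }\mu_i(F_i)\to\theta\le\theta_0.
\end{equation}

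Let $E_i$ minimize $\Per(E)+\Lambda\mu_i(E)$ among the sets $E\subset U_i$ with $\mu_i(U_i\setminus E)\le\theta_0$, and put $F_i=U_i\setminus E_i$. Comparison with $U_i$ gives $\Per(E_i)\le\Lambda\mu_i(F_i)+o(1)$, and the same bound follows for $\Per(F_i)$. By \eqref{eq:iso}, $\mu_i(F_i)\to0$. Thus $\mu_i(E_i\triangle\Gamma_i)+\Per(E_i)\to0$.

Let $h$ be Lipschitz with $0\le h\le1$ and $\mu_i(E_i\cap\{h>0\})\le\theta_0/2$. For large $i$, minimality gives $\Per(E_i\cap\{h<s\})\ge\Per(E_i)+\Lambda\mu_i(E_i\cap\{h\ge s\})$ for $0<s<1$. Integrate in $s$ and apply the coarea formula to $(1-h)\one_{E_i}$. This yields
\begin{equation}\label{eq:cheeger}
\Lambda\int_{E_i}h\le\int_{E_i}|\nabla h|.
\end{equation}
By homogeneity the restriction $h\le1$ can be dropped.

\textbf{Step 5.} \emph{The eigenvalue.}
Since (i) fails, there are Lipschitz functions with $\int_{E_i}u_i=0$, $\int_{E_i}u_i^2=1$ and $\int_{E_i}|\nabla u_i|^2<\alpha\lambda$. Let $\bar u_i$ be the truncation of $u_i$ at the levels $\pm\sqrt{2/\theta_0}$. Inequality \eqref{eq:cheeger} applies to $h=(u_i-\bar u_i)^2$ and gives $\|u_i-\bar u_i\|_{L^2(E_i)}\le2\sqrt\lambda/\Lambda$. Hence
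\[
S:=\lim_i\ \inf_c\int_{E_i}(\bar u_i-c)^2\ge\big(1-2\sqrt\lambda/\Lambda\big)^2>\alpha.
\]
Apply \eqref{eq:BV}, now with arbitrary $\tau\le1$, to a fixed multiple of $f_i=\bar u_i\one_{E_i}$. Here $g_i=|\nabla u_i|\one_{E_i}$, and $\nu_i(M_i)\to0$. The weak limit $f$ satisfies $\inf_c\int(f-c)^2d\mu\le S$. Since $\lambda_1(X)\ge\lambda$, we get
\[
\frac1\tau\Big(S-\frac S{1+\tau\lambda}\Big)\le\lim_i\frac1\tau\int f_i(f_i-R_\tau f_i)\le\alpha\lambda.
\]
Letting $\tau\to0$ gives $S\le\alpha$, a contradiction.
\end{proof}

\appendix
\section{The exponent cannot be lowered}\label{app}

\begin{proposition}
Let $n\ge2$ and $0<p<1$. For $K=0$, Theorem \ref{thm:main} is false with $\kappa(p,0)$ in place of $\kappa(1,0)$.
\end{proposition}

\begin{proof}
Let $h$ be the $2$-periodic function with $h(r)=1+|r|$ on $[-1,1]$, and let $h_i$ be its mollification at scale $1/i$. On the torus $T^n$ consider
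\[
g_i=dr^2+h_i(r)^2d\theta^2+g_{T^{n-2}},
\]
where the last factor is flat. Then $\rho_0=(h_i''/h_i)_+\le Ci\,\one_{\{|r|\le1/i\}}$, so $\kappa(p,0)^p\le Ci^{p-1}\to0$. The metrics converge uniformly to the metric $g$ defined by $h$.

Suppose that $\Omega_i$ and $G_i$ satisfy the conclusion of the theorem with $\delta_i\to0$. For a fixed polygonal curve, the translates that meet $\partial\Omega_i$ form a set of measure $O(\area(\partial\Omega_i))$. Applying this to almost minimizing curves shows that $d_{\Omega_i}\to d_g$ in measure on $T^n\times T^n$. For suitable $x_i\in G_i$, the spaces $(\Omega_i)_{x_i}$ therefore subconverge to $(T^n,d_g)$ with a multiple of its volume measure. This space would be $\RCD(0,n)$.

Take the probability measure that is uniform, in the flat coordinates, on the slab $\{|r-s|<\frac18\}$. For $|s|\le\frac14$ these measures form a Wasserstein geodesic. Up to a constant, their entropy is $-\fint_{s-1/8}^{s+1/8}\log h$, which has a strict maximum at $s=0$. On an $\RCD(0,n)$ space the entropy is convex along every Wasserstein geodesic \cite{AGS}, so this is a contradiction.
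\end{proof}

\end{document}
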